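\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{invariant}[theorem]{Invariant}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\load}{\operatorname{load}}

\title{Deterministic Fully Dynamic $(2+o(1))\Delta$-Edge Coloring\\ in $O(1)$ Worst-Case Update Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how fast a proper edge coloring can be maintained in an $n$-vertex graph of maximum degree at most $\Delta$ under edge insertions and deletions. Trying random colors maintains a $(2+\epsilon)\Delta$-edge coloring in $O(1/\epsilon)$ expected time per update. Without randomization, the best known update time for $O(\Delta)$ colors has been $O(\log\Delta)$, achieved by the $(2\Delta-1)$-edge coloring algorithm of Bhattacharya, Chakrabarty, Henzinger and Nanongkai [SODA 2018].

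We show that constant update time does not need randomization. For every constant $c$, we give a \emph{deterministic} algorithm that maintains a proper edge coloring with at most $(2+1/\log^c n)\Delta$ colors in $O(1)$ \emph{worst-case} time per update. Each edge is recolored at most twice in its lifetime.
\end{abstract}

\section{Introduction}

A proper edge coloring partitions the edges of a graph into matchings. If all degrees are at most $\Delta$, then an edge is adjacent to at most $2\Delta-2$ others. So with $2\Delta-1$ or more colors, a newly inserted edge always has a color that is free at both of its endpoints. The difficulty for a dynamic algorithm is to find such a color quickly.

Randomization makes this easy. With $(2+\epsilon)\Delta$ colors, a random color is free at both endpoints with probability $\Omega(\epsilon)$. This gives a folklore algorithm with $O(1/\epsilon)$ expected update time, which Wajc~\cite{Wajc} used to round dynamic fractional matchings. More involved randomized algorithms need only $(1+\epsilon)\Delta$ colors. For constant $\epsilon$ and large enough $\Delta$, their update time was brought down from polylogarithmic~\cite{DHZ,Chr23} to constant by Bhattacharya, Costa, Panski and Solomon~\cite{BCPS}; see also the recent work of Ghaffari and Peng~\cite{GP}.

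The known deterministic algorithms are slower. Barenboim and Maimon~\cite{BM} maintained an $O(\Delta)$-edge coloring in $\tilde O(\sqrt\Delta)$ worst-case time. Bhattacharya, Chakrabarty, Henzinger and Nanongkai~\cite{BCHN} improved this to $2\Delta-1$ colors and $O(\log\Delta)$ worst-case time, using a binary search over the palette. Christiansen~\cite{Chr24} obtained $(1+\epsilon)\Delta$ colors in $n^{o(1)}$ amortized time. To our knowledge, the update time of~\cite{BCHN} has not been improved for any palette of size $O(\Delta)$, even with amortization. This leaves the question of whether a deterministic algorithm can match the constant update time of random sampling.

We answer this question positively. Our algorithm uses $(2+\epsilon)\Delta$ colors and $O(1)$ worst-case time per update. The time remains constant when $\epsilon$ is any fixed inverse power of $\log n$, a range in which the bound for random sampling is polylogarithmic.

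\subsection{Our Techniques}

We divide the palette into blocks of polylogarithmic size. Inside one block, table lookups speed up the search of~\cite{BCHN} to constant time. It remains to find a block in which the two endpoints of an edge together leave room. This search takes logarithmic time, so we must share it among many edges. We compute a short \emph{list} of blocks on which each vertex of a given set has roughly its average load. Every edge between these vertices can then find a block of the list in constant time. A list costs polylogarithmic time per \emph{vertex}, and hence pays off in a subgraph of large average degree. But the input need not contain such a subgraph. Two ideas deal with this.

The first idea colors a star without doing expensive work at its leaves. Vertices occasionally take snapshots of their loads. We arrange the snapshots in $O(\log n)$ groups, following the logarithmic method of Bentley and Saxe~\cite{BS}. Each group has one list, \emph{all} of whose cyclic shifts are good for \emph{all} members. The center of a star therefore only has to choose one shift per group. This spreads the edges well at the center. However, a vertex that is a leaf of many stars may receive the same block again and again, which would make its snapshot useless.

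The second idea repairs this before it happens. Each edge is handled twice, at time $t_1$ together with other edges of its center, and at time $t_2$ together with other edges of its leaf. We then file the edge under a dyadic time interval determined by $t_1$ and $t_2$. Few vertices are handled during any interval, so we can afford to compute lists for the edges filed together and recolor them. Moreover, few edges are ever waiting at a leaf, because all of its edges that are filed together were in its queue at one common moment. Passing edges between their endpoints goes back to the orientation algorithm of Brodal and Fagerberg~\cite{BF}, and our use of time scales is related to Kowalik's analysis of that algorithm~\cite{Kow}.

\paragraph{Remark.} Our palette is larger than that of~\cite{BCHN} by a lower-order term, and we use recoloring and word-RAM table lookups. We obtain exactly $2\Delta-1$ colors in constant time only when $\Delta$ is polylogarithmic. For larger $\Delta$ we leave this open.

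\section{Notations and Preliminaries}

The input graph is simple and has vertex set $\{0,\ldots,n-1\}$. It starts with no edges, and its degrees never exceed a known bound $\Delta<n$. We work on a word RAM with $\Theta(\log n)$-bit words. An edge is deleted through a pointer that is returned when it is inserted. (An $n\times n$ table of these pointers allows deletion by endpoints.) Every edge stores its color explicitly. Let $L=\lceil\log_2 n\rceil$.

\begin{theorem}\label{th:main}
For every constant integer $c\ge0$, there is a deterministic algorithm that maintains a proper edge coloring with at most $(2+L^{-c})\Delta$ colors in $O(1)$ worst-case update time. It uses $O(n\Delta)$ space and preprocessing time, and recolors each edge at most twice.
\end{theorem}

At the cost of a constant factor, the palette can follow the current degrees.

\begin{corollary}
With the same bounds on time and space, we can maintain a proper edge coloring in which every edge $uv$ has a color in $\{1,\ldots,12\max(\deg u,\deg v)\}$.
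\end{corollary}
\begin{proof}
Every vertex $v$ numbers its edges $1,\ldots,\deg v$. After a deletion, its last edge takes the vacated number. Put an edge in class $j=\lceil\log_2 d\rceil$, where $d$ is the larger of its two numbers. An update changes the classes of $O(1)$ edges, and class $j$ has maximum degree at most $\min(2^j,\Delta)$. Color class $j$ with $3\cdot2^j$ colors of its own by Theorem~\ref{th:main}, and order these palettes by $j$. The color of the edge is then at most $6\cdot2^j\le12d$.
\end{proof}

The rest of the paper proves Theorem~\ref{th:main}. Hidden constants may depend on $c$, and we assume that $n$ exceeds a large constant. We start with the tool for small palettes.

\begin{lemma}\label{lm:small}
Fix $m\le L^{O(1)}$. After $o(n)$ preprocessing, subsets of $\{1,\ldots,m\}$ can be stored in $O(m)$ words each so that the following take $O(1)$ time: inserting an element, deleting an element, and, given two sets with $|X|+|Y|<m$, finding an element outside $X\cup Y$. An empty set is created in $O(m)$ time.
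\end{lemma}
\begin{proof}
Fix a tree of fan-out at most $\lceil\sqrt L\rceil$ and constant depth with $m$ leaves. For each set, every node stores how many elements lie below each of its children. These counters are packed into $O(\sqrt L\log L)$ bits, and an update changes $O(1)$ of them. If the counts of $X$ and $Y$ below a node sum to less than its number of leaves, then the same is true for one of its children. We read off such a child from a table of size $n^{o(1)}$, indexed by the two packed vectors and the packed vector of subtree sizes. Descending from the root leads to the required element.
\end{proof}

We fix the following parameters.
\begin{equation}\label{eq:par}
\begin{gathered}
h=20L^c,\qquad q=2h+7,\qquad r=6q^2L,\qquad \tau=L^5rqP,\qquad \Lambda=\tau/L^2,\\
\alpha=24\tau L,\qquad U=20\alpha L,\qquad C=(q+3)U,\\
k=\lceil\Delta/(hU)\rceil,\qquad T=\lfloor k/(L^4rq)\rfloor,\qquad J=\lceil\log_2(2nL)\rceil .
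\end{gathered}
\end{equation}
Here $P$ is a fixed power of $L$ that is large enough to bound the running times assigned to it below. These running times depend only on $L$, $q$ and $r$, so the definition is not circular. All parameters except $k$ and $T$ are $L^{O(1)}$, and $J+2\le2L$.

If $\Delta<hUL^4rq\alpha$, then we store the set of colors used at each vertex as in Lemma~\ref{lm:small} and color greedily with $2\Delta-1$ colors. From now on we assume that $\Delta\ge hUL^4rq\alpha$. In particular, $T\ge\alpha$.

The palette consists of $2\alpha$ \emph{temporary} colors and $k$ \emph{blocks} of $C$ colors each. The blocks are indexed by $\Z_k$. The number of colors is
\begin{equation}\label{eq:colors}
kC+2\alpha\le(2+10/h)\Delta+C+2\alpha\le(2+20/h)\Delta=(2+L^{-c})\Delta .
\end{equation}
Let $\load_v(b)$ be the number of edges at $v$ whose color is in block $b$. To \emph{place} an edge in block $b$ means to remove its color and give it a color of $b$ that is free at both endpoints.

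\paragraph{Time and records.}
A \emph{tick} consists of $\tau$ consecutive updates, and an \emph{era} consists of $T$ consecutive ticks. Both are numbered from $0$. An interval of integers is \emph{aligned} if it has the form $[x2^j,(x+1)2^j)$.

A \emph{record} $R$ of a vertex $v$ consists of a fixed \emph{snapshot} $s_R:\Z_k\to\{0,\ldots,q\}$ and a growing set of \emph{retired} blocks. The \emph{price} of a block $b$ is $\pi_R(b)=q$ if $b$ is retired, and $\pi_R(b)=s_R(b)$ otherwise. Every vertex has one \emph{current} record, which can be replaced only at the end of an era. A record is \emph{usable} while it is current and for one more era. The initial records have zero snapshots and no retired blocks. The \emph{mean} of a function on $\Z_k$ is its average value. The algorithm will satisfy the following invariant.

\begin{invariant}\label{inv}
\textup{(a)} Every snapshot has mean at most $h+1$. The price function of every current record has mean at most $h+2$.

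\noindent\textup{(b)} If $R$ is a usable record of $v$ and $s_R(b)<q$, then $\load_v(b)<(s_R(b)+2)U$.
\end{invariant}

\begin{corollary}\label{cor:safe}
Suppose that Invariant~\ref{inv}(b) holds, and that $u$ and $v$ have usable records $R$ and $R'$ with $s_R(b)+s_{R'}(b)<q$. Then the edge $uv$ can be placed in block $b$.
\end{corollary}
\begin{proof}
We have $\load_u(b)+\load_v(b)<(q-1+4)U=C$.
\end{proof}

\paragraph{Data Structures.}
Every vertex stores its loads and, as in Lemma~\ref{lm:small}, its used colors in each block and in the temporary palette. So the placement in Corollary~\ref{cor:safe} takes $O(1)$ time. A price function is stored in a balanced binary tree of partial sums, which gives its sum over any cyclic interval in $O(L)$ time. We retire a block by copying its path to the root~\cite{DSST}, in $O(L)$ time. Hence a pointer to a root gives a fixed \emph{version} of the price function that later retirements do not affect. The first version is the snapshot.

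A \emph{list} is a sequence $b_1,\ldots,b_r$ of blocks, possibly with repetitions. Retiring all blocks of a list in one record takes at most $P$ steps. To compute lists we use the binary search of~\cite{BCHN}: given interval sums of a function $F$ on $\Z_k$, repeatedly split the range in two and keep the part with the smaller average. After $O(L)$ queries this finds a point at which $F$ is at most its mean. The next lemma combines this search with a standard multiplicative weights argument; see Young~\cite{Young}.

\begin{lemma}\label{lm:list}
Consider $M\le2n^2$ functions $f:\Z_k\to\{0,\ldots,q\}$, each with mean at most $\mu$ and with interval sums available in $O(L)$ time. In $MP$ steps we can compute a list such that $\sum_{j=1}^rf(b_j)\le(\mu+1)r$ for each of these functions.
\end{lemma}
\begin{proof}
Start with weights $w_f=1$. In round $j$, use the binary search to find $b_j$ with $\sum_fw_ff(b_j)\le\mu\sum_fw_f$, and multiply each $w_f$ by $q^2+f(b_j)$. The weights are integers with $O(r\log q)$ bits, so the time per function is polynomial in $L,q,r$. Each round multiplies the total weight by at most $q^2+\mu$. Thus every $f$ satisfies
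\[
\prod_{j=1}^r\bigl(1+f(b_j)/q^2\bigr)\le M\bigl(1+\mu/q^2\bigr)^r .
\]
Take logarithms, and use $x-x^2/2\le\ln(1+x)\le x$ and $f(b_j)\le q$. This gives $\sum_jf(b_j)\le\mu r+r/2+q^2\ln M$. Finally, $q^2\ln M\le3q^2L=r/2$.
\end{proof}

\begin{lemma}\label{lm:profile}
For a vector in $\{0,\ldots,q\}^r$ we can build a \emph{profile} in $P$ steps, so that the following holds. Given the profiles of two vectors $x$ and $y$, each of sum at most $(h+3)r$, we can find an index $j$ with $x_j+y_j<q$ in $O(1)$ time.
\end{lemma}
\begin{proof}
The profile of $x$ consists of the two subsets $\{(j,z):z\le x_j\}$ and $\{(j,z):z>q-x_j\}$ of $\{1,\ldots,r\}\times\{1,\ldots,q\}$, stored as in Lemma~\ref{lm:small}. The first set of $x$ and the second set of $y$ have total size at most $(2h+6)r<qr$. An element $(j,z)$ outside both satisfies $x_j<z\le q-y_j$.
\end{proof}

Our last tool is a version of the well-known cup game~\cite{DS,LO}.

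\begin{lemma}\label{lm:cup}
Consider $n$ nonnegative counters that start at zero. In each round, a total of at most $f$ is added to them. Then a largest counter is decreased by at least $2f$ or set to zero. Further decreases are allowed at any time. Then no counter ever exceeds $3fL$.
\end{lemma}
\begin{proof}
Let $\Phi=\sum_ve^{x_v/(2f)}$, where $x_v$ are the counters. We show by induction that $\Phi\le en$ after every round. Let $x$ be the largest counter just before the required decrease. If $x<2f$, the bound is immediate. Otherwise, by convexity, $\Phi$ has grown by at most $\frac12e^{x/(2f)}$ in this round, and the decrease lowers it by at least $(1-1/e)e^{x/(2f)}$. Thus no counter ever exceeds $2f\ln(en)+f\le3fL$.
\end{proof}

\section{The algorithm: Handling edge insertions and deletions}

\noindent\textbf{Insertion of an edge.} We give the edge a temporary color that is free at both endpoints. We also create a \emph{token} that stores its endpoints. The edge and the token point to each other until the token is discarded.

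\smallskip\noindent\textbf{Deletion of an edge.} We free its color and update the loads. If its token still exists, we mark the token as dead. Dead tokens are processed like all others, except that placing their edges does nothing.

\smallskip
All other work is done by the procedure in Figure~\ref{fig:tick}. It takes $O(\tau)$ steps, and we execute $O(1)$ of them after each update of the tick. A single placement is never split between two updates. Every vertex has two FIFO queues of tokens, its \emph{first queue} and its \emph{second queue}. When we remove a given number of tokens from a queue that holds fewer, we remove all of them.

\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{0.93\textwidth}
\begin{enumerate}
\item Release the job of every aligned interval $[t-\rho,t)$ with $\rho\le\min(2^J,t)$. Its deadline is the start of tick $t+\rho$.
\item Select a vertex with a longest second queue, and then the vertex $t\bmod n$. For each of them, remove $16\tau$ tokens from its second queue, set $t_2=t$ for these tokens, and file them.
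\item Append every token created in tick $t-1$ to the first queues of both its endpoints. Select a vertex with a longest first queue, and then the vertex $t\bmod n$. For each selected vertex $v$, remove a set $X$ of $4\tau$ tokens from its first queue, delete them from the first queues of their other endpoints, set $t_1=t$ for them, and call STAR$(v,X)$.
\item Run the pending jobs for $\kappa\tau$ steps, earliest deadline first. Here $\kappa$ is a large constant.
\item Do this tick's share of the work on records and groups.
\end{enumerate}
\end{minipage}}
\caption{TICK$(t)$}\label{fig:tick}
\end{figure}

For a token in the set $X$ of Step~3, we call $v$ its \emph{head} and the other endpoint its \emph{tail}. We now describe the parts of the procedure.

\smallskip\noindent\textbf{Records.} Every vertex has a counter that increases by $r$ whenever a list is retired in one of its records. At the start of era $e$ we select a vertex with a largest counter and the vertex $e\bmod n$, and reset their counters. During the era we create a new record $R$ for each selected vertex $v$. For this we read the loads of $v$ one block at a time. If the value read for block $b$ is $\lambda_b$, then
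\[
s_R(b)=\min(q,\lfloor\lambda_b/U\rfloor).
\]
At the end of the era, $R$ becomes the current record of $v$, with no retired blocks.

\smallskip\noindent\textbf{Groups.} For $2^j\le n$, a \emph{group} of level $j$ consists of the records created in an aligned interval of $2^j$ eras. To \emph{prepare} a group, apply Lemma~\ref{lm:list} to the functions $b\mapsto s_R(i+b)$, for all records $R$ in the group and all $i\in\Z_k$. The resulting list $\sigma_1,\ldots,\sigma_r$ is the \emph{seed} of the group. For all these $R$ and $i$, store the profile of $(s_R(i+\sigma_1),\ldots,s_R(i+\sigma_r))$.

A group of level $0$ is prepared during its own era, after its snapshots have been read. A group of level $j\ge1$ is prepared during the $2^j$ eras that follow its interval. In both cases the work is spread evenly over the available ticks.

In era $e$, a current record that was created in era $e'$ has age $a=e-e'\in[1,n]$. Its \emph{active group} is the group of level $j=\max(0,\lfloor\log_2a\rfloor-1)$ that contains it. This group is already prepared, since $j=0$ or $a\ge2^{j+1}$. As $a<2^{j+2}$, at most five groups of each level are active. The initial records form one more group, with an arbitrary seed and the profile of the zero vector. So there are $O(L)$ active groups at any time.

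\smallskip\noindent\textbf{STAR$(v,X)$:} Partition $X$ according to the active group of the current record of the tail. For each nonempty part, with seed $\sigma$, do the following.
\begin{enumerate}
\item Let $R$ be the current record of $v$, and let $\pi$ be the present version of its price function. By binary search, find a shift $i$ for which $\sum_j\pi(i+\sigma_j)$ is at most its mean over all shifts. Let $b_j=i+\sigma_j$.
\item Build the profile of $(\pi(b_1),\ldots,\pi(b_r))$, and retire $b_1,\ldots,b_r$ in $R$.
\item For each token of the part, apply Lemma~\ref{lm:profile} to this profile and the profile that the group stores for the tail's record and shift $i$. Place the edge in the resulting block $b_j$, and append the token to the second queue of its tail.
\end{enumerate}
An interval sum in the first step is a sum of $r$ cyclic interval sums of $\pi$. So the first two steps take $O(P)$ time per part, and the whole call takes $O(|X|+LP)$ time.

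\smallskip\noindent\textbf{Filing a token.} Note that $t_1<t_2$. Let $\rho\le2^J$ be the largest power of two such that $t_1$ and $t_2$ lie in different aligned intervals of length $\rho$. Let $W$ be the one that contains $t_2$. We append the token to a sequence $F_W$, which is therefore sorted by $t_2$.

\smallskip\noindent\textbf{The job of an interval $W$.} For each head, take its tokens in $F_W$ in order and cut them into \emph{bundles} of $\tau$ consecutive tokens. The last bundle may be smaller. Assign each bundle to the smallest aligned interval $I\subseteq W$ that contains all its values of $t_2$. The tokens assigned to the same $I$ form a \emph{batch}. Call SETTLE on the nonempty batches, one after another.

\smallskip\noindent\textbf{SETTLE$(B)$:} Let $V(B)$ be the set of endpoints of the tokens in $B$.
\begin{enumerate}
\item For each $v\in V(B)$, fetch its current record $R_v$ and the present version $\pi_v$ of its price function. Compute a list $b_1,\ldots,b_r$ for the functions $\pi_v$ by Lemma~\ref{lm:list}.
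\item For each $v\in V(B)$, build the profile of $(\pi_v(b_1),\ldots,\pi_v(b_r))$, retire $b_1,\ldots,b_r$ in $R_v$, and then execute $\Lambda$ idle steps.
\item For each token in $B$, with endpoints $u$ and $v$, check whether $R_u$ and $R_v$ are still usable. If so, apply Lemma~\ref{lm:profile} to the two profiles, place the edge in the resulting block, and discard the token. If not, the token is \emph{late}, and we call SETTLE on this token alone.
\end{enumerate}
The idle steps limit the rate at which blocks are retired. Step~4 of TICK does not stop in the middle of a retirement, or while handling one token in the third step of SETTLE. This adds $O(\Lambda)$ steps to a tick. In particular, the call for a late token finishes within one tick. No record is replaced during this call, so the token cannot be late again. Apart from the calls for late tokens, SETTLE$(B)$ takes $O(|B|+\Lambda|V(B)|)$ steps.

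\section{Analysis of the algorithm}

The analysis consists of five lemmas. The first three bound the sizes of the queues, the batches and the jobs. They do not depend on which blocks are chosen.

\begin{lemma}\label{lm:queue}
Every vertex has at most $\alpha$ edges with temporary colors, and at most $\alpha$ tokens in its second queue. For every $W$, the sequence $F_W$ has at most $32\tau|W|$ tokens, at most $2|W|$ distinct heads, and at most $\alpha$ tokens with any given tail.
\end{lemma}

\begin{lemma}\label{lm:batch}
A vertex is an endpoint of at most $2\alpha$ tokens of any batch. The batches $B$ of the job of $W$ satisfy $\sum_B|V(B)|=O(L|W|)$.
\end{lemma}

\begin{lemma}\label{lm:deadline}
Every job finishes by its deadline. Consequently, at most $J+1$ jobs are pending during any tick.
\end{lemma}

The remaining two lemmas establish the invariant.

\begin{lemma}\label{lm:mean}
Invariant~\ref{inv}(a) always holds.
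\end{lemma}

\begin{lemma}\label{lm:load}
Invariant~\ref{inv}(b) always holds.
\end{lemma}

We prove the lemmas in this order in Sections~\ref{sec:queue}--\ref{sec:load}. Formally, each is proved for the execution up to the first failed search for an index or a color. The following proof shows that no such failure occurs.

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Lemma~\ref{lm:queue} and Lemma~\ref{lm:small}, an inserted edge always finds one of the $2\alpha$ temporary colors. By Invariant~\ref{inv}(a) and Lemma~\ref{lm:list}, the vectors stored by groups and those built by STAR have sum at most $(h+2)r$. The vectors built by SETTLE have sum at most $(h+3)r$. So Lemma~\ref{lm:profile} always applies. A price is never smaller than the corresponding snapshot value, and every placement is based on usable records. Hence Corollary~\ref{cor:safe} shows that every placement succeeds. The coloring is therefore proper after every update, and \eqref{eq:colors} bounds the number of colors. An edge is recolored at most once by STAR and once by SETTLE.

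It remains to check that a tick takes $O(\tau)$ time. Steps~1--3 take $O(\tau+LP)$ time. Step~4 takes $O(\tau)$ time, including $O(L^2)$ time to choose among the pending jobs. In Step~5, preparing a group of level $j$ takes $O(2^jkP)$ time, which is spread over $2^jT$ ticks. The bound for level $0$ also covers the creation of the records. At most one group per level is being prepared at a time. So Step~5 takes $O(LkP/T)=O(L^5rqP)=O(\tau)$ time. The remaining bookkeeping and the space bound are treated in Section~\ref{sec:impl}.
\end{proof}

\subsection{Proof of Lemma~\ref{lm:queue}}\label{sec:queue}

A tick adds at most $2\tau$ entries to the first queues. By Lemma~\ref{lm:cup}, their lengths are at most $6\tau L$. An edge at $v$ with a temporary color has its token in the first queue of $v$, unless the token is one of at most $2\tau$ that have not yet been appended, or one of at most $8\tau$ that were removed in the present tick. This gives at most $6\tau L+10\tau\le\alpha$ such edges.

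A tick adds at most $8\tau$ tokens to the second queues, and the next tick serves a longest one. By Lemma~\ref{lm:cup}, their lengths are at most $24\tau L=\alpha$. Step~2 selects each vertex at least once in any $n$ consecutive ticks, and $2L$ selections suffice to remove $\alpha$ tokens. Hence every token has $t_2-t_1\le2nL\le2^J$.

Let $W=[p,p+\rho)$. Every token of $F_W$ satisfies
\begin{equation}\label{eq:straddle}
p-\rho\le t_1<p\le t_2<p+\rho .
\end{equation}
Only the first inequality needs an argument. If $\rho<2^J$, then by the maximality of $\rho$, the times $t_1$ and $t_2$ lie in the same aligned interval of length $2\rho$. If $\rho=2^J$, it follows from $t_2-t_1\le2^J$.

At most $32\tau$ tokens are filed per tick, so $|F_W|\le32\tau\rho$. By~\eqref{eq:straddle}, each head was selected in Step~3 of a tick in $[p-\rho,p)$, so there are at most $2\rho$ heads. Also by~\eqref{eq:straddle}, all tokens of $F_W$ with tail $u$ were in the second queue of $u$ at the start of tick $p$. So there are at most $\alpha$ of them. \qed

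\subsection{Proof of Lemma~\ref{lm:batch}}

Consider the batch of an interval $I\subseteq W$. If $|I|=1$, all its tokens were filed in one tick, so there are at most $32\tau\le\alpha$ of them. Otherwise, every bundle assigned to $I$ has values of $t_2$ in both halves of $I$. The bundles of one head are consecutive pieces of a sorted sequence, so at most one of them has this property. A vertex is thus the head of at most $\tau$ tokens of the batch. By Lemma~\ref{lm:queue}, it is the tail of at most $\alpha$. This proves the first statement.

For the second statement we count heads and tails separately. The number of pairs $(v,B)$ such that $v$ is a head in $B$ is at most the number of bundles. By Lemma~\ref{lm:queue}, this is at most $|F_W|/\tau+2|W|\le34|W|$. If $u$ is a tail in the batch of $I$, then $u$ was selected in Step~2 of a tick in $I$. There are $2|W|$ such selections during $W$, and each tick lies in at most $J+1$ aligned subintervals of $W$. So the tails contribute at most $2(J+1)|W|$ pairs. \qed

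\subsection{Proof of Lemma~\ref{lm:deadline}}

\begin{claim}\label{cl:work}
Between its release and its deadline, the job of $W$ executes $O(|F_W|+\Lambda L|W|)$ steps. The hidden constant does not depend on $\kappa$.
\end{claim}
\begin{proof}
Let $\rho=|W|$. Forming the batches takes $O(|F_W|+\rho)$ steps. By Lemma~\ref{lm:batch}, the calls of SETTLE on them take $O(|F_W|+\Lambda L\rho)$ steps, not counting late tokens. A late token costs $O(\Lambda)$ steps, so it suffices to show that there are $O(\rho)$ of them.

If a token is late, then a record of one of its endpoints was replaced while its batch was being processed, and a full era has passed since. So there are no late tokens unless $\rho\ge T$. In that case at most $2(\rho/T+1)\le4\rho/T$ records are replaced between the release and the deadline. The job processes its batches one at a time, so each replacement concerns at most one batch. By Lemma~\ref{lm:batch}, it makes at most $2\alpha$ tokens late. Since $T\ge\alpha$, there are at most $8\rho$ late tokens.
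\end{proof}

Suppose that some deadline is missed, and let the first such deadline be the start of tick $d$. Call a job \emph{urgent} if its deadline is at most $d$. Let $a$ be minimal such that every tick in $[a,d)$ spends all $\kappa\tau$ steps of Step~4 on urgent jobs. The job that misses its deadline is pending throughout tick $d-1$, so $x=d-a\ge1$. Every urgent job that runs during $[a,d)$ was released in tick $a$ or later. Otherwise it would have been pending throughout Step~4 of tick $a-1$, contradicting the minimality of $a$.

These jobs have lengths $\rho\le x$, and there are at most $x/\rho$ of each length $\rho$. Their tokens were filed during $[a-x,d)$, so there are at most $64\tau x$ of them. By Claim~\ref{cl:work}, the number of steps that these jobs execute before tick $d$ is
\[
O\bigl(\tau x+\Lambda L(J+1)x\bigr)=O(\tau x).
\]
But they received $\kappa\tau x$ steps, a contradiction if $\kappa$ is large enough. Finally, the deadline of a job is the release time of the next job of the same length, and there are $J+1$ lengths. \qed

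\subsection{Proof of Lemma~\ref{lm:mean}}

Consider the values $\lambda_b$ that are read for a snapshot of $v$. An edge counted in $\lambda_b$ either was in block $b$ at the start of the era, or was placed there during the era. An era contains $O(\tau T)$ placements. Since $T\le k$ and $U=480\tau L^2$, this number is at most $kU$. Therefore $\sum_b\lambda_b\le\Delta+kU\le(h+1)kU$, and the snapshot has mean at most $h+1$.

Next we count retirements. In one tick, STAR retires $O(L)$ lists. A job executes $\Lambda$ idle steps between any two of its retirements. By Lemma~\ref{lm:deadline}, the jobs together therefore retire a list $O(\tau/\Lambda+J)=O(L^2)$ times per tick. So an era adds $O(TL^2r)$ to the counters of the vertices. By Lemma~\ref{lm:cup}, every counter is always at most
\[
O(TL^3r)=O\bigl(k/(Lq)\bigr)\le k/(2q).
\]
While a record of $v$ is current, the counter of $v$ is reset at most once, namely at the start of the last era in which the record is current. So a current record has at most $k/q$ retired blocks. They raise the mean of its price function by at most $1$. \qed

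\subsection{Proof of Lemma~\ref{lm:load}}\label{sec:load}

Fix a vertex $v$ and a block $b$. A \emph{pass} is the processing of one part in STAR, or one call of SETTLE. The call for a late token counts as a separate pass. We say that a placement is \emph{controlled} by a record $R'$ of $v$ if its pass fetched $R'$, and either the pass belongs to STAR and $v$ is the head, or the pass is a call of SETTLE and $v$ is an endpoint. In both cases $R'$ is usable at the time of the placement. The only other placements of edges at $v$ are those made by STAR with $v$ as the tail. We call an edge \emph{loose} if its latest placement is of this kind.

\begin{claim}\label{cl:loose}
At any time, $v$ has at most $(2J+3)\alpha$ loose edges.
\end{claim}
\begin{proof}
The token of a loose edge has tail $v$ and has not yet been settled. So it is in the second queue of $v$, or in a sequence $F_W$ whose job is unreleased or pending. At most $J+1$ nonempty sequences are unreleased, one for each length. By Lemma~\ref{lm:deadline}, at most $J+1$ jobs are pending. By Lemma~\ref{lm:queue}, each of these $2J+3$ places holds at most $\alpha$ tokens with tail $v$.
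\end{proof}

\begin{claim}\label{cl:control}
Each record $R'$ of $v$ controls at most $2\alpha(J+2)$ placements in block $b$.
\end{claim}
\begin{proof}
Consider a pass that makes such a placement. By Lemma~\ref{lm:profile}, block $b$ has price less than $q$ in the version that the pass fetched. So $b$ was not retired in $R'$ at that time. Moreover, the pass retires its list, which contains $b$, before it places any edge. It follows that the pass is in progress at the moment when $b$ is first retired in $R'$.

At most $J+2$ passes are in progress at any moment: one batch for each pending job, and either one part in STAR or one late token. A pass places at most $2\alpha$ edges at $v$, by Lemma~\ref{lm:batch} and because $4\tau\le2\alpha$.
\end{proof}

Now let $R$ be a usable record of $v$ with $s_R(b)<q$. The value read for block $b$ satisfies $\lambda_b<(s_R(b)+1)U$. For an initial record, we regard $\lambda_b=0$ as read before the first update.

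Suppose that $R$ was created in era $e$. A record that has been usable at some time since the reading was current in era $e-1$ or later. As $R$ is still usable, there are at most four such records of $v$: those current in eras $e-1$ and $e$, the record $R$, and its successor. For an initial record there are at most two.

Consider an edge at $v$ that is now in block $b$ but was not counted in $\lambda_b$. Its latest placement happened after the reading. So the edge is loose, or this placement was controlled by one of those four records. Claims~\ref{cl:loose} and~\ref{cl:control} give
\[
\load_v(b)\le\lambda_b+(2J+3)\alpha+8\alpha(J+2)\le\lambda_b+20\alpha L=\lambda_b+U<(s_R(b)+2)U .
\]
This proves the lemma. \qed

\subsection{Bookkeeping and space}\label{sec:impl}

Queues are doubly linked, and a token points to its entries. To find a longest queue in $O(1)$ time, we keep the vertices in buckets by queue length, with a pointer to the highest nonempty bucket. Lengths change by one at a time, so this costs $O(1)$ per change. The retirement counters are kept in a heap, and the $O(L)$ cost of a change is part of the retirement.

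Active groups and the aligned intervals of tokens and bundles are found from the most significant bit of a number with at most $J+1$ bits. A table of size $O(nL)$ provides this bit. STAR partitions its tokens using an array of $O(L)$ buckets, indexed by the level of the group and its position modulo $8$. Each job length has its own scratch arrays, indexed by vertices and by aligned subintervals. A job clears the entries that it has used.

The color sets take $O(nkC)=O(n\Delta)$ words. The edges, the tables and the scratch arrays also fit in this bound, as does the time to initialize them. A token leaves the first queues within $2nL$ ticks, by the argument used for second queues. So it is discarded within $O(nL)$ ticks of its creation. A record, its versions and its groups are no longer accessed after $O(n)$ eras and a further $O(nL)$ ticks. Both $T\tau$ and $L\tau$ are $O(\Delta)$. Thus each of these objects is needed for only $O(n\Delta)$ updates, during which $O(n\Delta)$ words are allocated. We allocate them from a circular buffer of $O(n\Delta)$ words. For the same reason, tick and era numbers can be stored modulo a power of two of polynomial size, with separate counters modulo $n$ for the selections. The bounds of Theorem~\ref{th:main} therefore hold for update sequences of any length.

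\end{document}
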